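\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Corollary}[theorem]{Corollary}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}

\title{Uniquely ergodic smooth diffeomorphisms with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Herman asked whether a smooth diffeomorphism of a closed manifold can be uniquely ergodic and have positive topological entropy. We show that it can. Every closed connected manifold of dimension at least four with a free circle action carries a uniquely ergodic $C^\infty$ flow of positive entropy, and all but countably many of its time-$t$ maps are uniquely ergodic. For flows the dimension is optimal. The examples come from a more general result, which confines all the recurrence of a smooth flow to a prescribed reversible subsystem of a geodesic flow.
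\end{abstract}

\section{Introduction}
A homeomorphism or a flow on a compact metric space is \emph{uniquely ergodic} if it has exactly one invariant Borel probability measure. A question of Herman (see \cite{Sun}, and the introduction of \cite{BCL} for its history) asks whether every smooth diffeomorphism $F$ of a closed manifold satisfies
\begin{equation}\label{Eq Herman}
h_{\mathrm{top}}(F)>0 \quad \Longrightarrow \quad F \text{ is not uniquely ergodic}.
\end{equation}
Without smoothness this is false. Counterexamples exist among subshifts \cite{HK, Gri}, and among homeomorphisms of manifolds, by work of B\'eguin, Crovisier and Le Roux \cite{BCL} that builds on Rees \cite{Rees}. On the other hand, Katok \cite{Katok} proved \eqref{Eq Herman} for $C^{1+\alpha}$ diffeomorphisms of surfaces, and Sun \cite{Sun} proved it for a class of skew products that are non-uniformly hyperbolic along the fibres. Herman \cite{Herman} constructed a minimal analytic diffeomorphism with positive entropy in dimension four, but it is not uniquely ergodic.

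In this paper we show that \eqref{Eq Herman} fails in the $C^\infty$ category.

\begin{theorem}\label{Main Coro}
Let $M$ be a closed connected manifold of dimension $d\geq 4$ that admits a smooth free action of the circle. Then there is a $C^\infty$ flow $(\varphi_t)$ on $M$ such that:
\begin{enumerate}
\item The flow is uniquely ergodic and has positive entropy.
\item For all but countably many $t\in \R$, the diffeomorphism $\varphi_t$ is uniquely ergodic and has positive topological entropy.
\end{enumerate}
\end{theorem}

Let us put this statement in context. First, it applies to all tori of dimension at least four, to $S^3\times S^1$, and to all odd dimensional spheres from $S^5$ on. On these manifolds Fathi and Herman \cite{FH} constructed uniquely ergodic diffeomorphisms of zero entropy. Secondly, the bound $d\geq 4$ is optimal for flows. Flows on surfaces have zero entropy, and a smooth three dimensional flow with positive entropy has either a fixed point or a closed orbit \cite{LS}. Next, the closest earlier work known to us is the recent paper of Lin and Tian \cite{LT}, who realize prescribed entropy functions on isolated minimal Cantor sets of smooth diffeomorphisms in every dimension $d\geq 3$. Their construction takes place inside a coordinate ball, and there are further invariant measures outside the Cantor set. The task here is to remove \emph{all} other invariant measures. In particular, our examples have no invariant measure of zero entropy. Finally, we do not decide \eqref{Eq Herman} for diffeomorphisms in dimension three. Also, our examples are not minimal, so we do not answer the version of Herman's question in which minimality is required as well.

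Theorem \ref{Main Coro} is a consequence of a realization result. Let $S$ be a complete hyperbolic pair of pants with three funnels. Let $(g_t)$ be the geodesic flow on its unit tangent bundle $T^1S$, and let $R$ be the flip $v\mapsto -v$. We call $\Lambda\subset T^1S$ \emph{reversible} if it is non-empty, compact, and invariant under both $(g_t)$ and $R$. A point $x$ is \emph{recurrent} for a flow $(\varphi_t)$ if $\varphi_{t_j}x\to x$ for some sequence $t_j\to+\infty$.

\begin{theorem}\label{Main Theorem}
Let $M$ be as in Theorem \ref{Main Coro}.
\begin{enumerate}
\item For every reversible set $\Lambda$ there are a $C^\infty$ flow $(\varphi_t)$ on $M$ and a smooth embedding $\iota:T^1S\to M$ such that $\varphi_t\circ\iota=\iota\circ g_t$ on $\Lambda$ for all $t$, and every recurrent point of $(\varphi_t)$ lies in $\iota(\Lambda)$.
\item There is a reversible set on which $(g_t)$ is uniquely ergodic and has positive entropy.
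\end{enumerate}
\end{theorem}

By the Poincar\'e recurrence theorem, the invariant measures of the flow in part (1) are exactly the images under $\iota$ of the invariant measures of $(g_t)|_\Lambda$. So, taking $\Lambda$ from part (2) gives Theorem \ref{Main Coro} part (1).

To deduce Theorem \ref{Main Coro} part (2), let $\mu$ be the invariant measure of the flow, and let $t\neq 0$. If $\varphi_t$ is not ergodic for $\mu$, then the ergodic flow $(\varphi_s)$ has an eigenfrequency $n/t$ with $n\in\Z\setminus\{0\}$. There are only countably many eigenfrequencies, so $\varphi_t$ is ergodic for all but countably many $t$. Fix such a $t$, and let $\nu$ be a $\varphi_t$-invariant probability measure. The average $\frac1t\int_0^t(\varphi_s)_*\nu\,ds$ is flow invariant, and hence equals $\mu$. As $\mu$ is an extreme point among the $\varphi_t$-invariant measures, $(\varphi_s)_*\nu=\mu$ for almost every $s$ between $0$ and $t$. Therefore $\nu=\mu$. Moreover, $h_{\mathrm{top}}(\varphi_t)=|t|\,h_\mu(\varphi_1)>0$.

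The construction resembles one that Algom and Wang \cite{AW} used in their work on the M\"obius disjointness conjecture. They drive a full shift by a clock whose non-zero steps are arranged in \emph{tents}: a run of $+1$'s is followed by an equally long run of $-1$'s. However long the tent is, the chaotic fibre ends up exactly where it started. We use tents in continuous time, and we let the fibre determine their length. In dimension four our basic vector field is
\begin{equation}\label{Eq field}
\widetilde V(w,\theta)=\rho(w)\sin\theta\cdot Z(w)+\big(1-\rho(w)\sin^2\theta\big)\,\partial_\theta ,\qquad (w,\theta)\in T^1S\times \R/2\pi\Z .
\end{equation}
Here $Z$ generates the geodesic flow, and $0\le\rho\leq 1$ equals $1$ exactly on $\Lambda$. The geodesic flow is run forward while $0<\theta<\pi$, and backward by the same amount while $\pi<\theta<2\pi$. Thus every orbit that completes a tent is closed. The exact cancellation comes from a mirror symmetry, as in Wilson's plug \cite{Wilson}. The clock $\theta$ stops only on $\Lambda\times\{\pm\pi/2\}$; this way of isolating a subset of a hyperbolic set is in the spirit of \cite{LT}.

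Two more steps are needed. The field \eqref{Eq field} has two copies of $\Lambda$, one on each slope of the tent. Since $R$ reverses time, we can identify them by passing to a quotient. It then remains to destroy the closed orbits. They fill an open set whose orbit space is a manifold with no compact components. Such a manifold has a function without critical points, and a very slow drift along its gradient removes all the recurrence from this open set.

For part (2) of Theorem \ref{Main Theorem} we adapt Grillenberger's construction \cite{Gri} to reduced words in a free group, keeping track of the symmetry under inversion.

\section{Proof of Theorem \ref{Main Theorem} Part (1)}

\subsection{Preliminaries}\label{Section pre}
Write $\T=\R/2\pi\Z$. Fix a smooth free action of $\T$ on $M$, and let $\Theta$ be its generating vector field. Let
$$W:=T^1S\times\R^{d-4}.$$
We let $g_t$ and $R$ act on $W$ through the first factor, and we denote the generator of $(g_t)$ by $Z$. We identify $T^1S$ with $T^1S\times\{0\}$, so that $\Lambda\subset W$. Define an involution of $W\times \T$ by
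$$D(w,\theta):=(Rw,\,\theta+\pi).$$

\begin{Lemma}\label{Lemma pre}
The following statements hold.
\begin{enumerate}
\item We have $R_*Z=-Z$, and $Rw\neq g_tw$ for all $w\in W$ and $t\in\R$.
\item There are a $\T$-invariant open set $N\subset M$ and a smooth double covering $p:W\times\T\to N$, with deck transformation $D$, such that $p_*\partial_\theta=\Theta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The relation $Rg_t=g_{-t}R$ gives $R_*Z=-Z$. If $Rw=g_tw$, then $R(g_{t/2}w)=g_{-t/2}Rw=g_{t/2}w$. This is impossible, since $R$ has no fixed points.

For part (2), identify $S$, as a smooth surface, with an open subset of $\R^2$. Let $\alpha:W\to\T$ be the Euclidean angle of the tangent vector. Then $\alpha\circ R=\alpha+\pi$, and
$$W/R\cong S\times(\R/\pi\Z)\times\R^{d-4}.$$
Since $\R^2\times(\R/\pi\Z)$ is an open solid torus in $\R^3$, we may regard $W/R$ as an open subset of $\R^{d-1}$. The action on $M$ is free, so $M\to M/\T$ is a principal bundle. A local trivialization gives an invariant open subset of $M$ that is equivariantly diffeomorphic to $\R^{d-1}\times\T$. Let $N$ correspond to $(W/R)\times\T$, and put
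$$p(w,\theta):=\big([w],\ \theta-\alpha(w)\big).$$
The preimage of $([w],s)$ consists of the point $(w,s+\alpha(w))$ and its image under $D$. So $p$ has the required properties.
\end{proof}

We will also use the following theorem of Hirsch \cite{Hirsch}. It is a special case of Phillips' submersion theorem \cite{Phillips} as well.

\begin{theorem}\label{Thm Hirsch}
Let $Q$ be a smooth manifold without boundary, none of whose connected components is compact. Then there is a smooth function $L:Q\to\R$ without critical points.
\end{theorem}

\subsection{Construction of a flow with exact tents}\label{Section construction}
Fix a reversible set $\Lambda$, and choose a compactly supported smooth function $\rho:W\to[0,1]$ with
$$\rho\circ R=\rho,\qquad \rho^{-1}(1)=\Lambda .$$
To obtain $\rho$, take a smooth $u:W\to[0,1]$ whose zero set is $\Lambda$, and a compactly supported smooth $\chi:W\to[0,1]$ that equals $1$ on $\Lambda$. Then average $\chi\cdot(1-u)$ with its composition with $R$.

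Define $\widetilde V$ on $W\times\T$ by formula \eqref{Eq field}. It equals $\partial_\theta$ outside the compact set $\supp\rho\times\T$, so it generates a complete flow $(\widetilde\psi_t)$. The speed of the clock is
$$v(w,\theta):=1-\rho(w)\sin^2\theta .$$
Note that $v\geq0$, that $v=1$ when $\theta\in\pi\Z$, and that
\begin{equation}\label{Eq zero set}
v^{-1}(0)=\Lambda\times\{\pm\pi/2\}.
\end{equation}
Let $m(w,\theta):=(w,-\theta)$. The field $\widetilde V$ has two symmetries:
\begin{equation}\label{Eq symmetries}
D_*\widetilde V=\widetilde V,\qquad m_*\widetilde V=-\widetilde V .
\end{equation}
Indeed, $\rho$ and $v$ are invariant under both maps. The map $D$ changes the signs of $\sin\theta$ and $Z$, and preserves $\partial_\theta$. The map $m$ changes the signs of $\sin\theta$ and $\partial_\theta$, and preserves $Z$.

By the first symmetry, $\widetilde V$ descends to $N$. The resulting field equals $\Theta$ outside the compact set
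$$C:=p(\supp\rho\times\T)\subset N.$$
We extend it by $\Theta$ to a $C^\infty$ vector field $V$ on $M$, and we denote the flow of $V$ by $(\psi_t)$. Finally, let
$$\iota(w):=p(w,\pi/2),\qquad w\in T^1S .$$
This is a smooth embedding, since $D$ maps $W\times\{\pi/2\}$ to the disjoint closed set $W\times\{-\pi/2\}$. On $\Lambda\times\{\pi/2\}$ we have $\widetilde V=Z$, and $\Lambda$ is $(g_t)$-invariant. Together with $R\Lambda=\Lambda$, this gives
\begin{equation}\label{Eq iota}
\psi_t\circ\iota=\iota\circ g_t \ \text{ on }\Lambda,\qquad p\big(\Lambda\times\{\pm\pi/2\}\big)=\iota(\Lambda).
\end{equation}

\subsection{Finding the recurrent orbits}\label{Section recurrent}
Let $\Sigma_0:=W\times\{0\}$ and $\Sigma_\pi:=W\times\{\pi\}$. Let $\widetilde U$ be the union of the orbits of $(\widetilde\psi_t)$ that meet both of these hypersurfaces. The flow is transverse to them, so $\widetilde U$ is open. It is invariant under $D$, which interchanges $\Sigma_0$ and $\Sigma_\pi$. It also contains $(W\setminus\supp\rho)\times\T$. The next Lemma is the cancellation along a tent.

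\begin{Lemma}\label{Lemma tent}
Every orbit $O\subset\widetilde U$ satisfies:
\begin{enumerate}
\item $O$ is closed, and it meets each of $\Sigma_0$ and $\Sigma_\pi$ in exactly one point.
\item $DO\neq O$.
\end{enumerate}
Moreover, the least period is a smooth function on $\widetilde U$.
\end{Lemma}
\begin{proof}
Let $x=(w,0)\in O$. Write $\widetilde\psi_tx=(w(t),\theta(t))$, where $\theta(t)\in\R$ is the continuous lift with $\theta(0)=0$. We have $mx=x$, and $m$ reverses the flow by \eqref{Eq symmetries}. Hence
$$w(-t)=w(t),\qquad\theta(-t)=-\theta(t).$$
The function $\theta(t)$ is non-decreasing, and its derivative is $1$ whenever $\theta(t)\in\pi\Z$. So it takes each value in $\pi\Z$ at most once. Since $O$ meets $\Sigma_\pi$, it takes some odd multiple of $\pi$ as a value. Being odd and continuous, it therefore equals $\pi$ at a unique time $t_0=t_0(w)>0$. Now, in $W\times\T$,
$$\widetilde\psi_{-t_0}x=(w(t_0),-\pi)=(w(t_0),\pi)=\widetilde\psi_{t_0}x .$$
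Thus $2t_0$ is a period. For $t\in(-t_0,t_0]$, the point $\widetilde\psi_tx$ lies in $\Sigma_0$ only if $t=0$, and in $\Sigma_\pi$ only if $t=t_0$. This proves part (1), and shows that $2t_0$ is the least period.

By transversality and the implicit function theorem, $t_0$ is smooth on $\Sigma_0\cap\widetilde U$, and the point at which an orbit meets $\Sigma_0$ depends smoothly on its initial point in $\widetilde U$. So the least period is smooth on $\widetilde U$.

For part (2), note that by \eqref{Eq field} the curve $w(t)$ stays on the $(g_t)$-orbit of $w$. So the only point of $O\cap\Sigma_\pi$ has the form $(g_sw,\pi)$. The orbit $DO$ contains $Dx=(Rw,\pi)$. If $DO=O$ then $Rw=g_sw$, contradicting Lemma \ref{Lemma pre} part (1).
\end{proof}

We now split $M$ into two $(\psi_t)$-invariant sets,
$$U:=p(\widetilde U)\cup(M\setminus C),\qquad K:=M\setminus U=p\big((W\times\T)\setminus\widetilde U\big).$$
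The set $U$ is open and $K$ is compact. The orbits in $\Lambda\times\{\pi/2\}$ meet neither $\Sigma_0$ nor $\Sigma_\pi$, so $\iota(\Lambda)\subset K$. In particular $K\neq\emptyset$.

\begin{Corollary}\label{Coro integral}
There is a smooth function $\ell:U\to\R$ without critical points such that $V\ell=0$.
\end{Corollary}
\begin{proof}
By Lemma \ref{Lemma tent} part (2), $p$ is injective on each orbit in $\widetilde U$. So it maps this orbit to a closed orbit of $V$ with the same least period. In $M\setminus C$ every orbit is closed, with least period $2\pi$. Hence the least period $T$ is a positive smooth function on $U$, constant along orbits. It follows that
$$s\cdot x:=\psi_{sT(x)}(x),\qquad s\in\R/\Z,$$
defines a smooth free action of the circle on $U$. Its orbit space $Q$ is therefore a smooth manifold without boundary, and the projection $q:U\to Q$ is a circle bundle.

Suppose that $Q$ has a compact component. Its preimage under $q$ is a non-empty subset of $M$ that is compact, open, and disjoint from $K\neq\emptyset$. This contradicts the connectedness of $M$. So Theorem \ref{Thm Hirsch} gives a function $L$ on $Q$ without critical points. Since $q$ is a submersion, $\ell:=L\circ q$ is as required.
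\end{proof}

\begin{Lemma}\label{Lemma K}
Every point of $K$ that is recurrent for $(\psi_t)$ lies in $\iota(\Lambda)$.
\end{Lemma}
\begin{proof}
Let $x=p(\tilde x)$ be such a point, so that $\tilde x\notin\widetilde U$. The lifted coordinate $\theta(t)$ along the orbit of $\tilde x$ is bounded, since otherwise the orbit would meet both $\Sigma_0$ and $\Sigma_\pi$. Therefore
$$\int_0^\infty v(\widetilde\psi_t\tilde x)\,dt<\infty .$$
The integrand is non-negative. Its derivative is bounded, because $\widetilde Vv$ is continuous and compactly supported. Hence the integrand tends to $0$ as $t\to\infty$. Being $D$-invariant, $v$ descends to a continuous function on $N$, and so the recurrence of $x$ forces $v(\tilde x)=0$. By \eqref{Eq zero set} and \eqref{Eq iota}, $x\in\iota(\Lambda)$.
\end{proof}

\subsection{Construction of the flow in Theorem \ref{Main Theorem}}\label{Section main proof}
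Fix a Riemannian metric on $M$, and let $\ell$ be as in Corollary \ref{Coro integral}. Its gradient may be unbounded near $K$, so we damp it. Take a locally finite partition of unity $(\chi_j)_{j\geq1}$ on $U$, consisting of smooth functions with compact support in $U$. Each field $\chi_j\nabla\ell$, extended by zero, is smooth on $M$. Choose $c_j>0$ so that $\|c_j\chi_j\nabla\ell\|_{C^j}\leq2^{-j}$. Then the series in
$$X:=V+\sum_{j\geq1}c_j\chi_j\nabla\ell$$
converges in $C^r$ for every $r$, so $X$ is a $C^\infty$ vector field on $M$. Let $(\varphi_t)$ be its flow. The following two Claims prove Theorem \ref{Main Theorem} part (1).

\begin{Claim}\label{Claim K}
The sets $K$ and $U$ are $(\varphi_t)$-invariant, and $\varphi_t=\psi_t$ on $K$. In particular, $\varphi_t\circ\iota=\iota\circ g_t$ on $\Lambda$.
\end{Claim}
\begin{proof}
We have $X=V$ on $K$, and $K$ is $(\psi_t)$-invariant. So every orbit of $V$ in $K$ is an integral curve of $X$. By uniqueness of solutions, $\varphi_t=\psi_t$ on $K$ for all $t\in\R$. Thus $K$ is $(\varphi_t)$-invariant, and so is its complement. The last assertion follows from \eqref{Eq iota}.
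\end{proof}

\begin{Claim}
Every recurrent point of $(\varphi_t)$ lies in $\iota(\Lambda)$.
\end{Claim}
\begin{proof}
For points of $K$ this follows from Claim \ref{Claim K} and Lemma \ref{Lemma K}. On $U$, Corollary \ref{Coro integral} gives
$$X\ell=\Big(\sum_{j\geq1}c_j\chi_j\Big)\,|\nabla\ell|^2>0 .$$
If $x\in U$, then its orbit stays in $U$, and so
$$\ell(\varphi_tx)\geq\ell(\varphi_1x)>\ell(x)\qquad\text{for all }t\geq1 .$$
Since $\ell$ is continuous at $x$, the point $x$ is not recurrent.
\end{proof}

\section{Proof of Theorem \ref{Main Theorem} Part (2)}
We work with the classical coding of the geodesic flow of a Schottky surface, see e.g. \cite[Chapter IV]{Dalbo}. Write $S=\Gamma\backslash\mathbb H^2$, where $\Gamma$ is a Schottky group freely generated by $\gamma_1,\gamma_2$. Let $P$ be a fundamental domain bounded by four disjoint geodesics that are paired by these generators. Let
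$$\mathcal A:=\{\gamma_1,\gamma_1^{-1},\gamma_2,\gamma_2^{-1}\}.$$
A word over $\mathcal A$ is \emph{reduced} if no letter is followed by its inverse. The \emph{inverse} of a finite or bi-infinite word is obtained by reversing its order and inverting each letter. Let $\Sigma\subset\mathcal A^\Z$ be the subshift of all bi-infinite reduced words.

Let $\Omega\subset T^1S$ be the compact set of vectors whose geodesics are bounded in both directions. A lift of such a geodesic crosses a sequence of tiles $\delta_nP$, $\delta_n\in\Gamma$, $n\in\Z$. Its \emph{code} is $(\delta_n^{-1}\delta_{n+1})_{n\in\Z}\in\Sigma$, which is defined up to a shift. The coding conjugates $(g_t)|_\Omega$ to a suspension flow over $\Sigma$ with a continuous positive roof function. Reversing a geodesic replaces its code by the inverse word.

Thus, the main point is the following Lemma.

\begin{Lemma}\label{Lemma subshift}
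There is a non-empty subshift $Y\subset\Sigma$, invariant under inversion, such that:
\begin{enumerate}
\item The topological entropy of $Y$ is at least $1/2$.
\item $Y$ is uniquely ergodic.
\end{enumerate}
\end{Lemma}
\begin{proof}
We define inductively sets $\cW_k$, each consisting of $n_k$ reduced words of a common length $m_k-1$. Let $\cW_0$ be the set of all reduced words of length $3$, so that $n_0=36$ and $m_0=4$. Let $\cW_{k+1}$ be the set of all reduced words of the form
\begin{equation}\label{Eq words}
u_1\,c_1\,u_2\,c_2\cdots c_{n_k-1}\,u_{n_k},
\end{equation}
where $u_1,\dots,u_{n_k}$ lists every word of $\cW_k$ exactly once, and $c_i\in\mathcal A$. Every ordering of $\cW_k$ occurs in \eqref{Eq words}, since each $c_i$ only has to avoid at most two of the four letters. Hence
\begin{equation}\label{Eq growth}
m_{k+1}=n_km_k,\qquad n_{k+1}\geq n_k!\geq(n_k/e)^{n_k}.
\end{equation}
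By induction, each $\cW_k$ is invariant under inversion.

Let $Y$ be the set of sequences in $\mathcal A^\Z$ all of whose finite subwords occur in words of $\bigcup_k\cW_k$. This is a subshift of $\Sigma$, and it is invariant under inversion. Every $u\in\cW_k$ occurs in some point of $Y$. Indeed, $u$ appears as $u_2$ in a word \eqref{Eq words}. Iterating this gives nested words that grow in both directions, and their union is a point of $Y$.

We prove part (1). By \eqref{Eq growth},
$$\frac{\log n_{k+1}}{m_{k+1}}\geq\frac{\log n_k}{m_k}-\frac1{m_k}.$$
Also $n_k\geq36$, so $m_k\geq4\cdot36^k$. Therefore, for every $k$,
$$\frac{\log n_k}{m_k}\geq\frac{\log36}{4}-\frac14\cdot\frac{36}{35}>\frac12 .$$
Since $Y$ has at least $n_k$ words of length $m_k-1$, its entropy is at least $1/2$.

For part (2), fix a word $b$ of length $r$, and let $\#(u)$ denote the number of occurrences of $b$ in a word $u$. Put
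$$a_k:=\frac1{m_{k+1}}\sum_{u\in\cW_k}\#(u)\in[0,1].$$
Each letter $c_i$ in \eqref{Eq words} belongs to at most $r$ occurrences of $b$. So every $z\in\cW_{k+1}$ satisfies
\begin{equation}\label{Eq count}
a_km_{k+1}\leq\#(z)\leq a_km_{k+1}+rn_k .
\end{equation}
Let $y$ be a word of length $n$ that occurs in $Y$. It is a subword of a word of $\cW_j$ for some $j\geq k+1$, and such a word consists of words of $\cW_{k+1}$ separated by single letters. So, apart from a prefix and a suffix of length at most $m_{k+1}$ each, $y$ is a concatenation of blocks $zc$ with $z\in\cW_{k+1}$ and $c\in\mathcal A$. Each block has length $m_{k+1}$. The number of occurrences of $b$ that start in the block $zc$ is between $\#(z)$ and $\#(z)+r$. By \eqref{Eq count},
$$\Big|\frac{\#(y)}{n}-a_k\Big|\leq\frac{2r}{m_k}+\frac{2m_{k+1}}{n}.$$
Integrate this against any invariant probability measure $\nu$ on $Y$, and let $n\to\infty$. We find that the cylinder $[b]$ satisfies $|\nu([b])-a_k|\leq2r/m_k$ for every $k$. Thus $\nu([b])=\lim_ka_k$ does not depend on $\nu$. As $b$ was arbitrary, $Y$ is uniquely ergodic.
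\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Theorem} Part (2)]
Let $Y$ be as in Lemma \ref{Lemma subshift}, and let $\Lambda\subset\Omega$ be the set of vectors whose code lies in $Y$. It is non-empty, compact and $(g_t)$-invariant. Since $Y$ is invariant under inversion, $R\Lambda=\Lambda$. So $\Lambda$ is reversible.

The flow $(g_t)|_\Lambda$ is conjugate to a suspension over $Y$ with a continuous positive roof function. The invariant probability measures of such a suspension are in bijection with those of its base, so the flow is uniquely ergodic. By the variational principle, the invariant measure of $Y$ has entropy at least $1/2$. By Abramov's formula \cite{Abramov}, the entropy of the flow is this entropy divided by the integral of the roof function, and is therefore positive.
\end{proof}

\end{document}
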